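\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\HH}{\mathrm H}
\newcommand{\E}{\mathcal E}
\newcommand{\mar}{\operatorname{mar}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Second Hilbert points of smooth canonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all sufficiently large $g$, we determine which smooth canonical curves of genus $g$ have a semistable second Hilbert point. Semistability fails exactly for double covers of curves of genus $h<g/5$, and for triple covers of curves of genus $h$ with Maroni invariant greater than $9h$. Every other curve has a stable $m^{th}$ Hilbert point for all $m\ge2$, except that balanced trigonal curves are strictly semistable for $m=2$.
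\end{abstract}
\maketitle

\section{Introduction}

The GIT quotients of finite Hilbert points of canonical curves are expected to give the late stages of the log minimal model program for $\overline M_g$, with the second Hilbert point coming last. Alper, Fedorchuk and Smyth showed that these quotients are non-empty. The canonical half of their main theorem is the following.

\begin{theorem}[\cite{AFS}]\label{T:AFS}
The $m^{th}$ Hilbert point $[C]_m$ of a generic canonical curve $C$ is semistable for every $m\ge2$.
\end{theorem}

Their proof uses openness of semistability, so it does not say which smooth curves satisfy the conclusion. Some do not: bielliptic curves of genus at least $7$ are non-semistable for $m=2$ \cite[\S5]{AFS}. Fedorchuk and Jensen \cite{FJ} proved that $[C]_2$ is semistable if $C$ lies on no quadric of rank $3$. They also showed that a trigonal curve is strictly semistable if its Maroni invariant is zero, and non-semistable otherwise. They left open both the classification of semistable smooth curves and the stability of the generic one. Genus $4$ is treated completely in \cite{CJL}.

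We solve both problems in large genus. For a triple cover $\pi\colon C\to B$, let $\E$ be the rank two bundle $\ker(\mathrm{tr}\colon\pi_*K_C\to K_B)$, and put
\[
\mar(\pi)=\max\{2\deg M-\deg\E : M\subset\E\text{ a line subbundle}\}.
\]
For $B=\PP^1$ this is the classical Maroni invariant.

\begin{theorem}[Main Result]\label{T:main}
There is a constant $g_0$ such that the following holds for every smooth canonical curve $C$ of genus $g\ge g_0$.
\begin{enumerate}
\item The point $[C]_2$ is non-semistable if and only if
\begin{enumerate}
\item[(a)] $C$ is a double cover of a curve of genus $h$ with $g>5h$, or
\item[(b)] $C$ is a triple cover $\pi$ of a curve of genus $h\ge0$ with $\mar(\pi)>9h$.
\end{enumerate}
\item If neither {\rm(a)} nor {\rm(b)} holds, then $[C]_m$ is stable for every $m\ge2$, unless $m=2$ and $C$ is trigonal.
\end{enumerate}
\end{theorem}

Thus in large genus the word ``generic'' in Theorem \ref{T:AFS} is replaced by a necessary and sufficient condition, and semistability is upgraded to stability. Covers of type (b) exist over every base curve, since a cyclic cover with $3n$ branch points defined by a line bundle of degree $n$ has Maroni invariant $n$. By \cite[Theorem 1.2]{FJ}, the theorem also gives the bound $\delta/\lambda\le7+6/g$ for every one-parameter family of stable curves of genus $g\ge g_0$ whose general fibre is a smooth canonical curve of neither type.

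Stability for $m=2$ is proved in Section \ref{S:stable}, non-semistability in Section \ref{S:unstable}, and the passage to $m\ge3$ in Section \ref{S:higher}. The last two steps work for all $g\ge7$. The constant $g_0$ needed in the first is effective but very large, and we do not settle small genera. Some restriction is necessary, because bielliptic curves of genus $6$ are strictly semistable \cite{FJ}. We do not consider bicanonical curves.

Bounding weights by chains of products of linear series goes back to Mumford and Gieseker \cite{Mum,Gie}. Lu and Zuo \cite{LZ} combined such chains in degree two with Castelnuovo's bounds to study slopes of fibred surfaces. The averaging over lattice paths in Lemma \ref{L:path} is the one in \cite[\S6.2]{AFS}. To get sharp bounds, we cut $\HH^0(K_C^2)$ into pieces over a subfield of $\CC(C)$ selected by the one-parameter subgroup, and use a different chain in each piece.

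\subsubsection*{Notation and conventions}
We work over $\CC$. The curve $C$ is smooth and non-hyperelliptic, $R_m=\HH^0(C,K_C^m)$, and $V=R_1$. A linear series is a non-zero vector space of sections, possibly with base points. Its \emph{field} is generated by the ratios of its elements, and it is \emph{birational} if this is the whole function field. The span of the products of two series is written $AA'$, and $t_+=\max(t,0)$.

\section{GIT background}

A \emph{weighted basis} of $V$ is a basis $x_1,\dots,x_g$ with integers $w_1\ge\dots\ge w_g=0$, where $w_1>0$. We put $V_i=\langle x_1,\dots,x_i\rangle$ and $\delta_i=w_i-w_{i+1}$. The spans of the monomials of weight at least $\tau$ filter $R_m$.

The \emph{weights} $\lambda_1\ge\lambda_2\ge\cdots$ of a filtered vector space are its jumps, counted with multiplicity. Their sum, the \emph{total weight}, is additive over the successive quotients of a chain of subspaces. The total weight $W_m(w)$ of $R_m$ is the largest weight of a monomial basis. In particular $W_1=\sum i\delta_i$. For $m\ge2$ set
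\[
f_m(w)=W_m(w)-m(2m-1)\frac{g-1}{g}\,W_1(w).
\]
The Hilbert--Mumford criterion \cite[\S2]{AFS} says that $[C]_m$ is stable (resp.\ semistable) if and only if $f_m>0$ (resp.\ $f_m\ge0$) for every weighted basis.

\begin{definition}
Fix the basis. A sequence $(S_i)_{i<J}$ is an \emph{estimate for $V_J$} if, for all $w_1\ge\dots\ge w_J=0$, the space $V_J^2$, filtered by the monomials in $x_1,\dots,x_J$, has total weight at least $\sum_{i<J}S_i\delta_i$.
\end{definition}

Convex combinations of estimates are estimates, and we often describe them by random choices. To prove $f_2>0$ it suffices to find an estimate for $V$ with
\begin{equation}\label{E:goal}
T_i:=S_i-6i+6i/g>0\qquad(1\le i\le g-1).
\end{equation}

\begin{lemma}\label{L:split}
Let $w'_i=\min(w_i,w_J)$, and let $I$ be a set of quadratic monomials that is independent in $R_2$. Then
\[
W_2(w)\ge W_2(w')+\sum_{e\in I}\bigl(w(e)-2w_J\bigr).
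\]
In particular, the terms with $i<J$ of an estimate for $V$ may be replaced by any estimate for $V_J$. The same holds with any linear series in place of $V$.
\end{lemma}

\begin{proof}
Write $\lambda_\nu=\min(\lambda_\nu,2w_J)+(\lambda_\nu-2w_J)_+$. The first term is at least the $\nu^{th}$ weight for $w'$. Also $\lambda_\nu$ is at least the $\nu^{th}$ largest weight in $I$, which bounds the sum of the second terms.
\end{proof}

\section{Products of linear series}

\subsection{Dimensions}
The following are forms of the classical bounds of Hopf and Castelnuovo.

\begin{lemma}\label{L:dim}
Let $A,A'$ be linear series of dimensions $a,a'$ on a smooth curve of genus $h$.
\begin{enumerate}
\item $\dim AA'\ge a+a'-1$.
\item If $A$ is birational, then $\dim AA'\ge a+a'-1+\min(a'-1,a-2,h)$.
\item If $A$ is birational and $A'$ is not, then $\dim AA'\ge a+2a'-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
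Imposing a general point on $A'$ lowers $a'$ by one and $\dim AA'$ by at least one. This proves (1), and reduces (2) to the case $a'\le\min(a-1,h+1)$.

In that case let $\Gamma$ be the moving part of the divisor of a general $s\in A$. By Clifford and Riemann--Roch, $\deg\Gamma\ge a-1+\min(a-1,h)\ge a+a'-2$. No non-zero element of $A'$ vanishes on $\Gamma$, because $a'<a$ and a divisor has only finitely many subdivisors. By uniform position \cite[III.1]{ACGH}, any $a'$ points of $\Gamma$ impose independent conditions on $A'$, and any $a-1$ do so on $A$. Hence any $a+a'-2$ do so on $AA'$. As $sA'$ vanishes on $\Gamma$, we get (2).

For (3), let $F'$ be the field of $A'$. The $F'$-span of $A$ has dimension at least two. Filter it by $F'$-subspaces spanned by elements of $A$, and apply (1) in each one-dimensional quotient.
\end{proof}

\subsection{Paths}
Suppose $A$ and $A'$ have bases with decreasing non-negative weights $w_\alpha$ and $w'_\beta$. Define the flags $A_\alpha,A'_\beta$ and the gaps $\delta_\alpha,\delta'_\beta$ as before, the last gap being the last weight. Suppose $AA'$ lies in a filtered space $P$ with non-negative weights, in which $A_\alpha A'_\beta$ has weight at least $w_\alpha+w'_\beta$. Put $\rho(\alpha,\beta)=\dim A_\alpha A'_\beta$.

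A \emph{path} goes from $(1,1)$ to $(a,a')$ by increasing one coordinate by one at each step. Let $\bar\beta(\alpha)$ be the largest $\beta$ with $(\alpha,\beta)$ on the path, and define $\bar\alpha(\beta)$ symmetrically.

\begin{lemma}\label{L:path}
For every path, the total weight of $P$ is at least
\[
\sum_\alpha\rho\bigl(\alpha,\bar\beta(\alpha)\bigr)\delta_\alpha+\sum_\beta\rho\bigl(\bar\alpha(\beta),\beta\bigr)\delta'_\beta .
\]
The same bound holds for the sum of the $\zeta$ largest weights if $\rho$ is replaced by $\min(\rho,\zeta)$, and for the sum of the others if $\rho$ is replaced by $(\rho-\zeta)_+$. Averaged over all paths, the coefficients of $\delta_\alpha$ and $\delta'_\beta$ in the display are at least
\begin{equation}\label{E:uniform}
(1+a'/a)\alpha-1\quad\text{and}\quad(1+a/a')\beta-1.
\end{equation}
\end{lemma}

\begin{proof}
We have $\lambda_\nu\ge w_\alpha+w'_\beta$ for $\nu\le\rho(\alpha,\beta)$. Summation by parts along the path gives the first assertions. By symmetry the mean of $\bar\beta(\alpha)$ is $1+(a'-1)\alpha/a$, so \eqref{E:uniform} follows from Lemma \ref{L:dim}(1).
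\end{proof}

We call the coefficient of $\delta_\alpha$ the \emph{contribution} at $\alpha$. If $A=A'$, the \emph{diagonal} path contributes $\rho(\alpha,\alpha)+\rho(\alpha,\alpha+1)$ at $\alpha<a$, and $2\rho(a,a)$ at $a$. The \emph{detour from $p$ to $q$} replaces part of the diagonal by $(p,p)\to(p,q)\to(q,q)$. It contributes $\rho(p,\alpha)+\rho(\alpha,q)$ for $p\le\alpha<q$, and changes nothing else. For example, the detour from $1$ to $g$ and Lemma \ref{L:dim}(2) give the estimate
\begin{equation}\label{E:boundary}
S_i=g+3i-2\quad\text{for }V.
\end{equation}

\begin{lemma}\label{L:square}
Let $A$ be birational on a curve of genus $h\ge1$, and let $k'\ge2$ be the last index with $A_{k'}$ not birational. Then $A^2$ has total weight at least $\sum Q_\alpha\delta_\alpha$, where
\[
Q_\alpha=\begin{cases}5\alpha-1&\alpha<k',\\ 5\alpha-2&\alpha=k',\\
4\alpha-1+\min(\alpha-2,h)+\min(\alpha-1,h)&k'<\alpha<a,\\
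4a-2+2\min(a-2,h)&\alpha=a.\end{cases}
\]
Thus $Q_\alpha\ge\min(5\alpha,4\alpha+2h)-3$. For $\alpha>k'$ one may use the contributions of any other path instead.
\end{lemma}

\begin{proof}
The last basis vector $y$ of $A_{k'+1}$ is not in the line spanned by $A_{k'}$ over its field. So the sum $A_{k'}^2+yA_{k'}$ is direct. The diagonal in the first summand, together with the monomials of the second, gives the values for $\alpha\le k'$. Conclude by Lemma \ref{L:split}, the diagonal path and Lemma \ref{L:dim}(2).
\end{proof}

\subsection{Rows}
Dividing by $x_1^m$, we regard $R_m$ as a subspace of $\CC(C)$. Let $F=\CC(B)$ be a subfield of finite index. The \emph{rank} of a series over $F$ is the dimension of its $F$-span. If $H\subset H'$ are $F$-subspaces with $\dim_FH'/H=1$, we call $(V_J\cap H')/(V_J\cap H)$ a \emph{row} of $V_J$. A non-zero row is a linear series on $B$, with an induced flag and induced weights.

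Products of rows map to subquotients of $V_J^2$, where the lemmas above apply. Contributions from different quotients of one chain of $F$-subspaces can be added. If $V_i$ induces subspaces of dimensions $\alpha,\beta,\gamma$ in rows $U,Y,Z$, we call $(\alpha,\beta,\gamma)$ the \emph{state} at $i$. The resulting $S_i$ is the sum of the contributions at $\alpha$, $\beta$ and $\gamma$, the contribution at $0$ being $0$.

\subsection{Triple covers}
Let $\pi\colon C\to B$ be a triple cover with $B$ of genus $h$. Let $M\subset\E$ be a line subbundle with quotient $N$, and put $a=\chi(M)$, $b=\chi(N)$. The map $\pi^*M\to K_C$ is non-zero, so $3\deg M\le2g-2$. Therefore
\begin{equation}\label{E:ab}
a+b+h=g,\qquad a-b=2\deg M-\deg\E,\qquad a+h\le2b+1,\qquad g\le3b+1.
\end{equation}

\section{Monomial bases and stability}\label{S:stable}

\begin{theorem}\label{T:stable}
Suppose $g$ is sufficiently large, $C$ is not trigonal, and neither {\rm(a)} nor {\rm(b)} holds. Then $[C]_2$ is stable.
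\end{theorem}

We fix a large absolute constant $l_0$, and then take $g$ large in terms of $l_0$. The symbol $O(1)$ denotes a quantity bounded independently of both.

Fix a weighted basis. Let $k$ be the last index with $V_k$ not birational. Let $l$ be the last index such that $V_l$ has rank at most $2$ over some subfield of finite index at least $4$. No four points of $C$ are collinear, by Clifford's theorem, so $l<g$.

The series $V_{k+1}$ has rank $2$ over the field $F$ of $V_k$. Hence if $l\le k$, then $F$ has index $2$ or $3$. This leaves four cases, treated in the four subsections below:
\begin{enumerate}
\item $k,l\le l_0$;
\item $l>\max(k,l_0)$;
\item $k\ge l$, $k>l_0$, and $F$ has index $2$;
\item $k\ge l$, $k>l_0$, and $F$ has index $3$.
\end{enumerate}

\subsection{Reduction to an initial segment}
Put $B_i=6i-1$ for $i\le g-3$, $B_{g-2}=6(g-2)-2$, and $B_{g-1}=6(g-1)-3$.

\begin{lemma}\label{L:tail}
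If $\max(k,l,6)<J<g$ and $w_1=\dots=w_J$, then $W_2\ge\sum_{i\ge J}B_i\delta_i$.
\end{lemma}

\begin{proof}
We claim that $\dim V_j^2\ge3j-2$ for $J\le j<g$. By Clifford's theorem, the image of $C$ in $\PP^{j-1}$ has degree at least $2j-1$. Its general hyperplane section $\Gamma$ imposes at least $2j-3$ conditions on quadrics, and at most $\dim V_j^2-j$. If the claim fails, then $\Gamma$ imposes exactly $2j-3$ conditions, and every quadric through $\Gamma$ lifts to a quadric through the curve.

Castelnuovo's lemma \cite[III.2]{ACGH} says that $2n+3$ or more points in general position in $\PP^n$ which impose only $2n+1$ conditions on quadrics lie on a rational normal curve. So the quadrics through $\Gamma$ cut out such a curve, and the image of $C$ lies on a surface of minimal degree. As $j\ge7$, this is a rational scroll, possibly a cone. Its ruling gives a rational subfield over which $V_j$ has rank $2$. The index is at least $4$ because $C$ is neither hyperelliptic nor trigonal. This contradicts $j>l$, and proves the claim.

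For $J<j<g$, delete from the monomials spanning $V_j^2$ first $x_j^2$, then $x_{j-1}x_j$, and then the lighter of $x_{j-1}^2$ and $x_{j-2}x_j$. This gives
\[
\lambda_{3j-3}\ge w_{j-1}+w_j,\qquad \lambda_{3j-4}+\lambda_{3j-5}\ge2w_{j-1}+w_{j-2}+w_j .
\]
Also $\lambda_\nu\ge2w_J$ for $\nu\le3J-3$, $\lambda_{3g-5}\ge2w_{g-1}$, $\lambda_{3g-4}\ge w_{g-1}$ and $\lambda_{3g-3}\ge0$. Adding these inequalities proves the lemma.
\end{proof}

Call $J$ \emph{good} if $J>\max(k,l,l_0)$ and $V_J$ has an estimate $(6+\frac1{100})i-O(1)$.

\begin{prop}\label{P:good}
If there is a good index, or if $k,l\le l_0$, then $f_2>0$.
\end{prop}

\begin{proof}
It suffices to show that $B_i-\frac15$ is an estimate for $V$. Indeed, write it as $6i-\epsilon_i$, and use \eqref{E:boundary} instead with probability $5/(4g)$. Then
\[
T_i\ge\frac54-\epsilon_i+\frac{9i-10}{4g}.
\]
This is positive for $g\ge24$, since $\epsilon_i=\frac65$ for $i\le g-3$ and $\epsilon_i\le\frac{16}5$ always.

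Let $J$ be good. The monomials $x_1x_j$ with $j\le J$ give the estimate $J+i$ for $V_J$. Use it with probability $1/1000$, and the given estimate otherwise. As $J>l_0$, we obtain the estimate $6i$ for $V_J$. Lemmas \ref{L:split} and \ref{L:tail} finish this case.

Now let $k,l\le l_0$. Put $J_s=10^s(l_0+1)$ and $n=30J_0$; we may assume $g>J_n$. For $0\le s<n$, apply Lemmas \ref{L:split} and \ref{L:tail} with $J=J_s$ and $I=\{x_1x_j:j\le J_{s+1}\}$. We get the estimate for $V$ equal to
\[
J_{s+1}+i\quad(i<J_s),\qquad B_i-(J_{s+1}-i)_+\quad(i\ge J_s).
\]
It is at least $B_i$ unless $J_s\le i<J_{s+1}$. Use it with probability $1/(5J_{s+1})$. With the remaining probability use $J=J_0$ and $I=\varnothing$. The result is at least $B_i-\frac15$ for $i\ge J_0$, and at least $n/5=6J_0$ for $i<J_0$.
\end{proof}

\subsection{Covers of degree at least four}

\begin{prop}
If $l>\max(k,l_0)$, then there is a good index.
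\end{prop}

\begin{proof}
Let $F'$ be a field as in the definition of $l$. The spaces $H_2=F'V_l$ and $H_3=F'V_{l+1}$ have dimensions $2$ and $3$. Write $H_2=\langle1,y\rangle$. Since $V_l$ is birational, $y$ generates $\CC(C)$ over $F'$, and so has degree at least $4$. Hence $\dim H_2^2=3$ and $\dim H_2H_3\ge4$.

Thus multiplication by $x_{l+1}$ is a non-zero map $H_2\to H_2H_3/H_2^2$. Choose a line $H_1\subset H_2$ containing its kernel. For $j>l$, let $U,Y,Z$ be the rows of $V_j$ for $0\subset H_1\subset H_2\subset H_3$. Call their dimensions $a\ge0$, $b\ge1$, $c\ge1$, and put $s=a+b\ge l$. Consider the chain
\[
0\subset H_1^2\subset H_1H_2\subset H_2^2+H_1H_3\subset H_2H_3.
\]
Its quotients receive, in order, $UU$; $UY$; both $YY$ and $UZ$; and $YZ$. None of these products has zero divisors. For the last one this is due to the choice of $H_1$.

Let $J$ be the first $j>l$ for which $V_j\not\subset H_3$ or $c\ge s/20$. To see that it exists, suppose $V\subset H_3$ and take $j=g$. Lemma \ref{L:dim}, applied to $(V\cap H_2)^2$ and $YZ$, gives $3(s+c)-3\ge3s+b+c-4$. If $a\ge1$, the products $UU,UY,UZ,YZ$ give $3(s+c)-3\ge4a+2b+2c-4$. So $b\le2c+1$ and $a\le b+c+1$. Hence $s\le5c+3$, and $c\ge s/20$.

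From now on the rows are those of $V_J$, so $c\le s/20+1\le s/19$. If $a\ge1$, then \eqref{E:uniform} gives the following estimates for $V_J$, up to $O(1)$:
\begin{align}
UU,UY,YY,YZ:&\quad(5+\tfrac ba)\alpha+(6+\tfrac{a+c}b)\beta+(1+\tfrac bc)\gamma,\tag{I}\\
UU,UY,UZ,YZ:&\quad(6+\tfrac{b+c}a)\alpha+(2+\tfrac{a+c}b)\beta+(2+\tfrac sc)\gamma,\tag{II}\\
UU,UY,UZ,Ux_J:&\quad(7+\tfrac ba)\alpha+(1+\tfrac ab)\beta+(1+\tfrac ac)\gamma.\tag{III}
\end{align}
The third requires $x_J\notin H_3$. It uses the chain $H_1^2\subset H_1H_2\subset H_1H_3\subset\CC(C)$, so it is valid for any line in $H_2$ in place of $H_1$. As $i=\alpha+\beta+\gamma$ for $i<J$, we need a combination with all three coefficients at least $6+\frac1{100}$.

\emph{Suppose $a\ge s/100$ and $c\ge s/20$.} Use (I) with probability $q=\min\bigl(1,\frac{b+c/2}{a+c}\bigr)$, and (II) otherwise. The coefficient of $\alpha$ is at least $6+c/2a$. That of $\beta$ is $2+4q+(a+c)/b$. This is at least $6+c/b$ if $q=1$, and at least $6+2c/(a+c)$ otherwise, since $4x+1/x\ge4$. The coefficient of $\gamma$ is at least $1+\max(b,a-c/2)/c\ge s/2c\ge9$.

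\emph{Suppose $a\ge s/100$ and $x_J\notin H_3$.} Use (I) with probability $q=(1-\frac a{5b})_++\frac1{500}\le1$, and (III) otherwise. The coefficient of $\beta$ is $1+a/b+5q\ge6+\frac1{100}$. That of $\alpha$ is $7+b/a-2q>6.2$, since $\frac ba+\frac{2a}{5b}>\frac54$. Finally $qb+(1-q)a\ge s/3$, as one sees separately for $a\le b$, for $b<a\le2b$ and for $a>2b$. So the coefficient of $\gamma$ is at least $7$.

\emph{Suppose $a<s/100$.} Let $a',b'\ge1$ be the dimensions of the rows of $A=V_J\cap H_2$ for $0\subset F'\subset H_2$, and put $\eta=\min(1,b'/a')$. We claim that $A^2$ contributes $(5+\eta)(\alpha+\beta)-O(1)$. If $b'\le a'$, this follows from \eqref{E:uniform}. Otherwise, since $x_1\in F'$, some member of the flag of $A$ has two rows of equal dimension. Up to that member \eqref{E:uniform} gives the coefficient $6$. From there on use Lemma \ref{L:split} and the diagonal, noting that the three products of the two rows give $\dim A_j^2\ge3j-3$.

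Adding $YZ$ gives the estimate
\[
(5+\eta)\alpha+(6+\eta+\tfrac cb)\beta+(1+\tfrac bc)\gamma-O(1).
\]
If $a\ge1$, average it with (I), which makes the coefficient of $\alpha$ larger than $50$. This succeeds if $c\ge s/20$ or $b'\ge s/7$. In the remaining case $x_J\notin H_3$ and $b'<s/7$, and (III) for the line $F'$ has all coefficients at least $7$.
\end{proof}

In the last two cases write $F=\CC(B)$, with $B$ of genus $h\ge1$. The row $U=V\cap F$ has $U_\alpha=V_\alpha$ for $\alpha\le k$, and $U_k$ is birational on $B$. Let $k'<k$ and $Q_\alpha$ be as in Lemma \ref{L:square}, and put $\alpha_0=\max(k',h+1)+1$. By Lemma \ref{L:dim}(2), the product of $U$ with any row satisfies
\begin{equation}\label{E:gain}
\rho(\alpha,\beta)\ge\alpha+\beta-1+\min(\beta-1,h)\qquad(\alpha\ge\alpha_0).
\end{equation}
Note that a state with $i>\alpha$ has $\alpha\ge k>\max(k',l_0)$.

\subsection{Double covers}

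\begin{prop}
If $k\ge l$, $k>l_0$ and $F$ has index $2$, then $f_2>0$.
\end{prop}

\begin{proof}
Here $h\ge g/5$, and the rows are $U$ and $Y=V/U$. Suppose some state has $\alpha\le2h+1$ and $\beta\ge\alpha/20$. Let $(a,b)$ be the first one, at the index $J$. Lemma \ref{L:square} and \eqref{E:uniform} give the estimate $(6+b/a)\alpha+(1+a/b)\beta-O(1)$ for $V_J$. Since $a/20\le b\le a/20+1$, the index $J$ is good.

Assume there is no such state. The anti-invariant forms lie in one $F$-line. So either $U$ is the space of these forms, or it embeds in $\HH^0(K_B)$. In both cases $\dim Y\ge h-1$, and the final state shows that $a:=\dim U\ge2h+2$. Hence $a=g-h\le4h$ and $\dim Y=h$.

In $UU$ use Lemma \ref{L:square}. In $UY$ take the path that steps from $\beta$ to $\beta+1$ at $\alpha=\max(\alpha_0,a-3(h-\beta))$. With probability $\frac12$, modify it by taking the first four such steps at $\alpha=1$. Put $c=a-\alpha$ and $c'=h-\beta$. For $\alpha\ge\alpha_0$ and $c\ge1$ we have $\bar\beta(\alpha)-1\ge h-\lceil c/3\rceil$. So by \eqref{E:gain} the total contributions at $\alpha$ and at $\beta$ satisfy
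\begin{align*}
S^U_\alpha&\ge6\alpha\quad(\alpha<\alpha_0),&S^U_\alpha&\ge6\alpha+4h-a-4+c/3\quad(\alpha\ge\alpha_0),\\
S^Y_\beta&\ge h/2\quad(\beta\ge1),&S^Y_\beta&\ge a+2h-2-5c'\quad(\beta\ge5).
\end{align*}
Since $4h-a-4+6a/g\ge\frac45$, we have $S^U_\alpha>6\alpha-6\alpha/g$ for every $\alpha$. This proves \eqref{E:goal} when $\beta\le h/12$.

If $\beta>h/12$, then $\alpha>k'$, and our assumption on the states gives $\alpha>h+1$. Hence $T_i\ge c/3+c'-6(c+c')/g$, which is positive for $i<g$.
\end{proof}

\subsection{Triple covers}

\begin{prop}
If $k\ge l$, $k>l_0$ and $F$ has index $3$, then $f_2>0$.
\end{prop}

\begin{proof}
The series $V$ has rank $3$ over $F$, because $C$ is not trigonal and so has no three collinear points. Let $J$ be the first index $i>k$ at which $V_i$ has rank $3$ or $i-\alpha\ge\frac35\alpha$.

Suppose $\alpha\le4h+2$ at $J$. Let $a,b$ be the dimensions of the rows of $V_J$ for $0\subset F\subset FV_{k+1}$, and put $x=b/a$. Lemma \ref{L:square} gives $Q_\alpha\ge\frac92\alpha-4$. So $UU,UY,YY$ give the estimate $(\frac{11}2+x)\alpha+(5+\frac1x)\beta-O(1)$. If $V_J$ has rank $2$, then $\frac35\le x\le\frac35+\frac1a$ and $J$ is good. Otherwise $x<\frac35$, and we replace $YY$ by $Ux_J$ with probability $\frac35-x$. The coefficients become $6.1$ and $2.6+4x+1/x\ge6.6$, so again $J$ is good.

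We may therefore assume that
\begin{equation}\label{E:early}
a:=\dim U\ge4h+3,\qquad\text{and}\qquad i-\alpha<\tfrac35\alpha\ \text{ whenever }\alpha\le4h+2.
\end{equation}
As $a>h$, the space $U$ meets $\HH^0(\E)$. Hence $U=\HH^0(M)$ for a non-special line subbundle $M\subset\E$. Let $H$ be the generic fibre of $\E$. The rows of $V$ for $0\subset F\subset H\subset\CC(C)$ are $U$, $Y=\HH^0(N)$ and $Z=\HH^0(K_B)$. Their dimensions $a,b,h$ satisfy \eqref{E:ab}, and by hypothesis
\[
d:=a-b\le9h.
\]
From \eqref{E:ab} we get $b\ge\frac52h+1$, so $g>7h$ and $N$ is very ample. The three quotients of the same chain for $R_2$ receive $UU$; $UY$; and both $UZ$ and $YY$.

\smallskip\noindent\emph{The choice of paths.}
Put $p=\max(k'+1,4h+3)\le a$. Let $t$ and $\zeta$ be random integers, each equal to the floor or the ceiling of its mean, with means
\[
\bar t=9h-1+3a/g,\qquad\bar\zeta=6h-7h/g.
\]
Then $\zeta\in\{6h-1,6h\}$. Also $t\ge d$, since $d=9h$ forces $3a>g$.
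\begin{itemize}
\item In $UU$ use Lemma \ref{L:square}, taking the detour from $p$ to $a$ with probability $3/g$.
\item In $UY$ let $\beta^*(\alpha)$ be the largest $\beta$ that occurs with $\alpha$ in a state. Use the path with $\bar\beta(a)=b$ and
\[
\bar\beta(\alpha)=\begin{cases}\max(1,\beta^*(\alpha))&\alpha<p,\\ \max(\beta^*(\alpha),\,h+1,\,\alpha+1-t)&p\le\alpha<a.\end{cases}
\]
\item Bound the $\zeta$ largest weights of the last quotient by $UZ$, stepping from $\gamma$ to $\gamma+1$ at $\alpha=\max(\alpha_0,4\gamma+2)$.
\item Bound its other weights by the diagonal in $YY$, taking the detour from $2h$ to $b-1$ with probability $3/g$.
\end{itemize}
Let $T_U(\alpha)$ be the mean total contribution at $\alpha$ minus $(6-6/g)\alpha$, and define $T_Y,T_Z$ likewise. We must show that $T=T_U+T_Y+T_Z$ is positive at every state except the final one. In formulas for these quantities, $\bar\alpha$ and $\bar\beta$ stand for their means.

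By \eqref{E:gain}, the contribution at $\gamma<h$ is at least $6\gamma$, and at $\gamma=h$ it is $\zeta$. Thus
\begin{equation}\label{E:TZ}
T_Z(\gamma)\ge0\quad(\gamma<h),\qquad T_Z(h)=-h/g.
\end{equation}

\smallskip\noindent\emph{States with $\alpha<p$.}
The contribution at $\alpha$ is at least $Q_\alpha+\alpha+\min(\alpha,6h-1)$, which is at least $6\alpha$. If $\beta+\gamma>0$, then $l_0<\alpha\le4h+2$ and $\beta+\gamma<\frac35\alpha$ by \eqref{E:early}. In particular $\gamma=h$ forces $\alpha>h$. This settles the states with $\beta=0$.

If $\beta\ge1$, then $(\alpha,\beta)$ is on the path for $UY$. For $\alpha\le h+1$, the products $UU,UZ,UY$ contribute at least $9\alpha+2\beta-O(1)$ at $\alpha$ and $\beta$. For $\alpha\ge h+2$ they contribute at least
\[
(4\alpha+2h)+\tfrac32\alpha+2\bigl(\alpha+\beta+\min(\beta,h)\bigr)-O(1).
\]
Both quantities are at least $6(\alpha+\beta)+\alpha/10-O(1)$, so $T>0$.

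\smallskip\noindent\emph{States with $\alpha\ge p$ and $\beta\le h$.}
For $p\le\alpha<a$, the products $UU$, $UY$ and $UZ$ contribute at least
\[
4\alpha-1+2h+\tfrac3g(p+a-1-2\alpha),\qquad\alpha+\bar\beta(\alpha)-1+h,\qquad\zeta.
\]
At $\alpha=a$ they contribute at least $4a-2+2h$, $a+b-1+h$ and $\zeta$. Hence
\begin{align}
T_U(\alpha)&\ge\bar\beta(\alpha)-\alpha+9h-2+\frac{3a+5h+6}g\ge\frac{5h+6}g\qquad(p\le\alpha<a),\label{E:TU}\\
T_U(a)&\ge9h-d-3+\frac{6a-7h}g=9h-d+\frac{3d-10h}g\ge\frac{17h}g.\label{E:TUa}
\end{align}
At any state with $\alpha\ge p$ and $\beta\ge1$ we have $\bar\alpha(\beta)\ge p$. So for $1\le\beta\le h$ the product $UY$ contributes at least $p+2\beta-2>6\beta$ at $\beta$. Thus $T_Y\ge0$, and $T>0$ by \eqref{E:TZ}.

\smallskip\noindent\emph{States with $\alpha\ge p$ and $\beta>h$.}
Put $n_1=\bar\alpha(\beta)+\beta-1+h$ and $n_2=4\beta-1-10h$. The product $UY$ contributes at least $n_1$ at $\beta$. We claim that $UY$ and $YY$ together contribute on average at least
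\begin{equation}\label{E:claim}
n_1+n_2+\tfrac3g(b-2-2\beta).
\end{equation}
For $\beta<2h$ this holds because $n_2<-3$.

Let $2h\le\beta<b$, and consider first the diagonal. If $Y_\beta$ is birational on $B$, then $\beta\ge h+2$, and the diagonal contributes at least $n_2$ by Lemma \ref{L:dim}(2). If not, it contributes at least $(n_2-2h)_+$, while $UY$ contributes at least $n_1+\beta-1-h$ by Lemma \ref{L:dim}(3). Now $\beta-1-h$ is at least $2h$ if $\beta>3h$, and at least $n_2$ if $\beta\le3h$. So the sum is at least $n_1+n_2$ in all cases.

For $2h\le\beta\le b-2$ the detour contributes at least
\[
(2h+\beta-1)+(\beta+b-2)-12h=n_2+b-2-2\beta,
\]
which proves \eqref{E:claim}. At $\beta=b-1$ the detour changes nothing, and we exceed \eqref{E:claim} by $3b/g\ge1-1/g$. At $\beta=b$ the product $YY$ contributes at least $4b-2+2h-2\zeta\ge n_2-1$, which suffices because $3(b+2)\ge g$. This proves the claim, and so
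\begin{equation}\label{E:TY}
T_Y(\beta)\ge\bar\alpha(\beta)-\beta-9h-2+3(b-2)/g.
\end{equation}

Suppose $\alpha<a$. Then $\bar\beta(\alpha)+\bar\alpha(\beta)\ge\alpha+\beta+1$ for each value of $t$. This is clear if $\bar\alpha(\beta)>\alpha$. Otherwise put $\alpha'=\bar\alpha(\beta)\le\alpha$, so that $\bar\beta(\alpha')>\beta$. If $\beta^*(\alpha')>\beta$, then $\alpha'=\alpha$ and the inequality holds. If not, then $\alpha'\ge\beta+t$, and it follows from $\bar\beta(\alpha)\ge\alpha+1-t$. Adding \eqref{E:TZ}, \eqref{E:TU} and \eqref{E:TY} now gives
\[
T\ge-3+(3a+3b+4h)/g=h/g>0.
\]

Suppose $\alpha=a$ and $\beta<b$. Then $\bar\alpha(\beta)\ge\min(a,\beta+t)$, that is, $\bar\alpha(\beta)-\beta-d\ge\min(b-\beta,t-d)$. Using the excess at $\beta=b-1$, we obtain
\[
T\ge\min(2,\bar t-d)-5+\frac{6a+3b-8h-7}g
=\min\Bigl(\frac{3a-11h-7}g,\ 9h-d+\frac{3d-14h-7}g\Bigr).
\]
The two terms are at least $(h+2)/g$ and $(13h-7)/g$, so $T>0$.

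Finally, suppose $(\alpha,\beta)=(a,b)$, so that $\gamma<h$. The contribution at $b$ is at least $(a+b-1+h)+(4b-2+2h-2\bar\zeta)$. Hence $T_Y(b)\ge d-9h-3+(6b+14h)/g$. With \eqref{E:TUa} this gives $T\ge h/g>0$.
\end{proof}

This completes the proof of Theorem \ref{T:stable}.

\section{Non-semistability results}\label{S:unstable}

The weights for (a) below extend those used for bielliptic curves in \cite{AFS,FJ}. For $h=0$, those for (b) are the ones in \cite{FJ}.

\begin{prop}\label{P:unstable}
If $g\ge7$ and {\rm(a)} or {\rm(b)} holds, then $[C]_2$ is non-semistable.
\end{prop}

\begin{proof}
In case (a), write $V=\HH^0(B,L)\oplus\HH^0(K_B)$, where $\deg L=g-1$. Give the summands the weights $1$ and $0$. Monomials of weight $2$ lie in $\HH^0(L^2)$, which has dimension $2g-1-h$. So $W_2\le5g-4-h$, and
\[
f_2\le5h-g+2-6h/g.
\]
This is negative if $g\ge5h+2$, and also if $g=5h+1$ and $h\ge2$.

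In case (b), choose $M$ with $d=a-b>9h$. By \eqref{E:ab} we have $b\ge d+h-1$, so $g\ge30h+1$ and $M,N$ are non-special. Give the weight $1$ to $\HH^0(M)$, the weight $0$ to a complement in $\HH^0(\E)$, and the weight $-1$ to $\HH^0(K_B)$. Adding a constant to all weights does not change $f_2$.

Monomials of weight $2$ lie in the image of $\HH^0(M^2)$, of dimension $2a+h-1$. Those of positive weight lie in the image of $\HH^0(M\otimes\E)$, of dimension $3a+b+2h-2$. Thus $W_2\le5a+b+3h-3$, while $W_1=a-h$. It follows that
\[
f_2\le(9h-d)\Bigl(1-\frac3g\Bigr)+\frac{18h}g\le\frac{18h+3}g-1<0.\qedhere
\]
\end{proof}

\section{Stability of higher Hilbert points}\label{S:higher}

\begin{prop}\label{P:higher}
Let $g\ge5$. If a weighted basis has $f_2\ge0$, then it has $f_m>0$ for all $m\ge3$.
\end{prop}

\begin{proof}
Let $O=\CC[[t]]$, with fraction field $\KK$, and extend the scalars of $R=\bigoplus R_m$ to $\KK$. The \emph{degree} of an $O$-lattice in $R_m$ is minus the valuation of its determinant in a complex basis. Let $\Lambda=\bigoplus O\,t^{-w_i}x_i$, and let $\Lambda_m\subset R_m$ be the image of $\operatorname{Sym}^m\Lambda$. Then $\deg\Lambda_m=W_m$.

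Let $\Res(x,y)$ be the Chow form of $C$. It is the irreducible polynomial of bidegree $(2g-2,2g-2)$ on $V\times V$ that vanishes when $x$ and $y$ have a common zero. For a lattice $\Lambda'\subset V$, let $E(\Lambda')$ be the maximum of $-\val\Res$ on $\Lambda'\times\Lambda'$. It is attained at a general pair. A canonical curve is linearly stable by Clifford's theorem, hence Chow stable \cite[Theorem 4.12]{Mum}. So $E(\Lambda')\ge(4-4/g)\deg\Lambda'$ for all $\Lambda'$, and with $E=E(\Lambda)$ we have
\[
f_\infty:=E-(4-4/g)W_1>0.
\]

\emph{Saturation.} Let $X$ be the normalized blow-up of $C\times\operatorname{Spec}O$ along the base ideal of $\Lambda$. Let $\mathcal L$ be the line bundle that $\Lambda$ generates on $X$. Put $\tilde\Lambda=\HH^0(X,\mathcal L)$, and let $\Delta$ be the length of $\tilde\Lambda/\Lambda$. Fix general $x,y\in\Lambda$. They generate $\mathcal L$, and $x$ vanishes on no component of the special fibre.

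For $y'\in\tilde\Lambda$, the ratio $\Res(x,y')/\Res(x,y)$ is the product of the values of $y'/y$ at the zeros of $x$. It is therefore integral. Repeating this in the first variable, with $y'$ general, gives $E(\tilde\Lambda)=E$. Hence
\begin{equation}\label{E:Delta}
\Delta\le g f_\infty/(4g-4).
\end{equation}
Moreover,
\begin{equation}\label{E:sat}
\Lambda_2\cap xV\subset x\tilde\Lambda,\qquad\Lambda_2\cap(xV+yV)\subset x\tilde\Lambda+y\tilde\Lambda.
\end{equation}
The first inclusion holds because $X$ is normal. For the second, the Koszul sequence embeds $\HH^0(\mathcal L^2)/(x\tilde\Lambda+y\tilde\Lambda)$ in $\HH^1(X,\mathcal O_X)$. This module equals $\HH^1(C,\mathcal O_C)\otimes O$, since $X$ is a normal modification of a regular surface \cite[\S1]{Lip}. So it is torsion-free.

\emph{Determinants.} The canonical ring is Gorenstein and free over $\KK[x,y]$, and $A=R/(x,y)$ has Hilbert function $(1,g-2,g-2,1)$. Lift bases of the images of $\Lambda_1,\Lambda_2,\Lambda_3$ in $A$ to elements $a_i\in\Lambda_1$, $b_j\in\Lambda_2$ and $c\in\Lambda_3$. Together with $1$ they generate a free $O[x,y]$-module $P$, with $P_m\subset\Lambda_m$ and $P_1=\Lambda$. Let $D_m$ be the determinant of the evident basis of $P_m$. Up to non-zero complex constants,
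\[
D_mD_{m-2}=D_{m-1}^2\Res\quad(m\ge4),\qquad
\det\Bigl(\frac{a_ib_j}c\Bigr)\Bigl(\frac{D_3D_1}{D_2^2\Res}\Bigr)^{g-2}=\frac{D_2}{D_1\Res},
\]
where $a_ib_j/c$ is computed in $A_3$. Indeed, in each identity the ratio of the two sides does not depend on the bases of $A$ or on their lifts. It is thus a unit on $\{\Res\ne0\}\subset V\times V$, and so a constant times a power of $\Res$. The power is zero by homogeneity: the degree of $D_m$ in $(x,y)$ is $2$ for $m=1$, and $m(m+1)+2(g-2)(m-1)^2+(m-2)(m-3)$ for $m\ge2$.

The entries $a_ib_j/c$ lie in $O$. Put $\ell_m=\deg P_m$ and $n=m-2$. Taking valuations gives
\begin{equation}\label{E:ell}
\ell_m\ge(m-1)\ell_2-n\ell_1+\binom{m-1}2E+\frac n{g-2}(\ell_2-\ell_1-E).
\end{equation}

\emph{Lengths.} Let $\tau_m=W_m-\ell_m$ be the length of $\Lambda_m/P_m$. Let $\tau'_m$ be the corresponding length for the images of these lattices in $R/(x)$. By \eqref{E:sat}, we have $\tau_2\le2\Delta$ and $\tau_2'\ge\tau_2-\Delta$. Since $P$ is free, multiplication by $y$ gives $\tau'_{m+1}\ge\tau'_m$, and multiplication by $x$ gives $\tau_m\ge\tau_{m-1}+\tau'_m$. Hence $\tau_m\ge(m-1)\tau_2-n\Delta$. Substituting in \eqref{E:ell}, we find
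\[
f_m\ge\Bigl(m-1+\frac n{g-2}\Bigr)f_2+n\Bigl[\Bigl(\frac{m-1}2-\frac1{g-2}\Bigr)f_\infty-\frac{g\Delta}{g-2}\Bigr].
\]
By \eqref{E:Delta} the bracket is at least $\dfrac{3g^2-16g+12}{4(g-1)(g-2)}f_\infty$, which is positive for $g\ge5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Curves of type (a) or (b) are non-semistable by Proposition \ref{P:unstable}. Let $C$ be of neither type. If $C$ is trigonal, its Maroni invariant is zero, and $[C]_2$ is strictly semistable by \cite[Corollary 3.2]{FJ}. Otherwise $[C]_2$ is stable by Theorem \ref{T:stable}. In both cases Proposition \ref{P:higher} gives stability for all $m\ge3$.
\end{proof}

\end{document}
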